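# Breaking the logarithmic barrier for $\ell_p$-norm multiway cut, balanced partitioning and small-set expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an $O(\log^{3/4}n)$-approximation for $\ell_p$-norm multiway cut, for every $p\in[1,\infty]$ and any number of terminals. We obtain the same ratio, in the usual bicriteria sense, for small-set expansion and for min-sum and min-max balanced $k$-partitioning. For these problems and for min-max multiway cut, the best known ratio as a function of $n$ was $O(\log n)$. The proof combines a Lipschitz approximation lemma, which replaces the Arora–Rao–Vazirani structure theorem, with a heat-kernel decomposition.

## 1. Introduction

Let $G=(V,E)$ be an undirected graph on $n$ vertices with edge weights $w\ge0$. Let $\delta(S)$ be the weight of the edges leaving $S$. The *$\ell_p$-cost* of a partition $(P_i)$ is $\|(\delta(P_i))_i\|_p$. We study three problems.

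- **$\ell_p$-norm multiway cut** [CW]. Given $k$ terminals, minimize the $\ell_p$-cost over partitions into $k$ parts with one terminal in each. The case $p=\infty$ is min-max multiway cut.
- **Balanced $k$-partitioning.** Minimize the $\ell_p$-cost over partitions into $k$ parts of size at most $\lceil n/k\rceil$. The classical cases are $p=1$ (min-sum) and $p=\infty$ (min-max).
- **Small-set expansion.** Given $s$, minimize $\delta(S)/|S|$ over $0<|S|\le s$.

Chandrasekaran and Wang [CW] gave an $O(\log^{3/2}n\log^{1/2}k)$-approximation for the first problem. They asked whether $O(\log n)$, or even $O(\log^{1-1/p}n)$, is possible. The best previous ratios known to us are below. In the last three rows, size bounds may be exceeded by a constant factor.

| Problem | Previous ratios | Worst case in $n$ |
|---|---|---|
| $\ell_p$-norm multiway cut, $p>1$ | $O(\log^{1/2}n\,\log^{1/2+1/p}k)$ [CJ+] | $\log^{1+1/p}n$ |
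| Min-max multiway cut | $O(\sqrt{\log n\log k})$ [BF+] | $\log n$ |
| Min-sum $k$-partitioning | $O(\log n)$ [ENRS], $O(\sqrt{\log n\log k})$ [KNS] | $\log n$ |
| Min-max $k$-partitioning | $O(\sqrt{\log n\log k})$ [BF+] | $\log n$ |
| Small-set expansion | $O(\log n)$ [R], $O(\sqrt{\log n\log(n/s)})$ [BF+], $O(\log s)$ (Hasan and Chwa, see [ALLS]) | $\log n$ |

For the last two rows, [ALLS] also gives ratios logarithmic in the size of the optimal cut, which is again $\log n$ in the worst case. For two parts, Arora, Rao and Vazirani [ARV] achieved $O(\sqrt{\log n})$. With polynomially many parts that gain was lost, and the semidefinite relaxation of [KNS] has integrality gap $\Omega(\log k)$ even for $k=n^{\Omega(1)}$.

### Results

Write $\log x=\max\{1,\ln x\}$ and
$$D(N,k)=\min\Big\{\log^{3/4}N,\ \sqrt{\log N\,\log k}\Big\}.$$

**Theorem 1.** Fix $\varepsilon\in(0,1]$. There are randomized polynomial-time algorithms that achieve the following with high probability, for every $p\in[1,\infty]$ and $k\ge2$. The implied constants do not depend on $p$.

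**(a)** An $O(D(n,k))$-approximation for $\ell_p$-norm multiway cut.

**(b)** For balanced $k$-partitioning with $N=\lceil n/k\rceil$, a partition into at most $k$ parts of size at most $(2+\varepsilon)N$, with $\ell_p$-cost $O_\varepsilon(D(N,k))$ times the optimum. If more than $k$ parts are allowed in the output, the size bound is $(1+\varepsilon)N$.

**(c)** For small-set expansion, a nonempty set $S$ with $|S|\le(1+\varepsilon)s$ whose ratio $\delta(S)/|S|$ is $O_\varepsilon(D(s,n/s))$ times the optimum.

All three ratios are $O(\log^{3/4}n)$. Part (a) answers the first question of [CW] for all $p$ and gives the bound in their second question for $p\ge4$. Section 5 shows that attaining that bound for any fixed $p\in(1,2)$ would beat the ARV ratio for balanced cuts in quasi-polynomial time.

Parts (b) and (c) need their slack in size. We claim no improvement for exact Minimum Bisection.

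### The method

We round a semidefinite solution, whose intended clusters have size $N$, in three steps.

1. Move each vector slightly, so that the new Euclidean distances are at most $O(\sqrt{\log N})$ times the old *squared* distances.
2. Use a heat kernel to cut the graph into clusters that are too large by a factor $e^\tau$. This costs $O(\sqrt{(\log N)/\tau})$ times the total Euclidean edge length.
3. Remove the factor $e^\tau$ by Gaussian rounding. This costs $O(\sqrt\tau)$ times the same length.

The costs of steps 2 and 3 add, and $\tau\approx\sqrt{\log N}$ gives the exponent $\frac12+\frac14$.

Step 2 avoids the gap of [KNS] because our relaxation bounds the sum of *all* inner products with a given vector, including very small ones. This constraint is mentioned in [BF+], but the rounding there only uses a bound on the mass of nearby vectors.

**Conventions.** For a function $y$ on vertices, $y(S)=\sum_{v\in S}y_v$. We write $E(U)$ for the edges inside $U$, and $w(A,B)$ for the weight between $A$ and $B$. As is customary, we treat semidefinite programming, eigenvalue computations and Gaussian sampling as exact.

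## 2. Three rounding lemmas

### 2.1 Lipschitz approximation

**Lemma 2.** Let $d$ be a pseudometric on a finite set $U$, and let $\phi_u$ be unit vectors with $\|\phi_u-\phi_v\|^2\le2d(u,v)$. Suppose every ball $B_u=\{v:d(u,v)\le\frac12\}$ has at most $M$ points. Let $\eta>0$ and $L=10\sqrt{2\ln(2M)}/\eta$. Then one can find in polynomial time vectors $F_u$ with
$$\|F_u-\phi_u\|\le\eta,\qquad \|F_u-F_v\|\le L\,d(u,v)\qquad(u,v\in U).$$

*Proof.* The requirements are linear in the joint Gram matrix of the $\phi_u$ and $F_u$. They form a semidefinite program, so it suffices to prove existence.

Let $\chi$ truncate real numbers to $[-L/4,L/4]$, and let $g$ be a standard Gaussian vector. Define
$$\Psi_u(g)=\max_{v\in U}\big\{\chi(\langle g,\phi_v\rangle)-L\,d(u,v)\big\},\qquad F_u=\mathbb E[g\,\Psi_u(g)].$$
The triangle inequality gives $|\Psi_u(g)-\Psi_v(g)|\le L\,d(u,v)$. Hence, for every unit vector $\theta$,
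$$\langle F_u-F_v,\theta\rangle\le L\,d(u,v)\,\mathbb E|\langle g,\theta\rangle|\le L\,d(u,v).$$
This proves the second inequality.

The function $\Psi_u$ is 1-Lipschitz in $g$, so Gaussian integration by parts gives $F_u=\mathbb E\,\nabla\Psi_u(g)$. A point outside $B_u$ never attains the maximum: its value is below $-L/4$, while the value of $u$ is at least $-L/4$. Put
$$Z_1=\max_{v\in B_u}|\langle g,\phi_v\rangle|,\qquad Z_2=\max_{v\in B_u,\ \phi_v\ne\phi_u}\frac{|\langle g,\phi_v-\phi_u\rangle|}{\|\phi_v-\phi_u\|},$$
with an empty maximum equal to $0$. Each is the largest absolute value of at most $M$ standard Gaussians, so each has mean at most $\sqrt{2\ln(2M)}$.

On the open set $\{Z_1<L/4\}$, the truncation is inactive on $B_u$. There, almost everywhere, $\nabla\Psi_u=\phi_v$ for a maximizer $v\in B_u$. Comparing the values of $v$ and $u$ gives
$$\tfrac L2\|\phi_v-\phi_u\|^2\le L\,d(u,v)\le\langle g,\phi_v-\phi_u\rangle\le Z_2\|\phi_v-\phi_u\|.$$
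Thus $\|\nabla\Psi_u-\phi_u\|\le2Z_2/L$ on this set. Outside it, $\|\nabla\Psi_u-\phi_u\|\le2\le8Z_1/L$. Therefore
$$\|F_u-\phi_u\|\le\mathbb E[8Z_1+2Z_2]/L\le\eta.\qquad∎$$

The construction applies McShane's extension formula to a random linear functional, in the spirit of the extension theorem of [JL]. With $M=n$, and since $\ell_2$ embeds isometrically in $L_1$, the lemma already gives the ARV bound for balanced separators without chaining. We need its stronger conclusion, that $F$ is close to $\phi$ at every point.

### 2.2 Heat-kernel decomposition

The next lemma adapts the random-walk argument of Arora, Barak and Steurer [ABS]; see [OW] for a continuous-time version. It uses two maps at once: $F$ has short edges, while $\phi$ has small inner products.

**Lemma 3.** Let $U\subseteq V$ carry vertex weights $\nu_u\ge1/N$, where $N\ge1$. Let $\phi_u$ be unit vectors whose inner products $K_{uv}=\langle\phi_u,\phi_v\rangle$ satisfy
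$$K_{uv}\ge0,\qquad \sum_{v\in U}\nu_vK_{uv}\le2\quad\text{for all }u\in U.$$
Let the vectors $F_u$ satisfy $\|F_u-\phi_u\|\le\frac14$ and $\sum_{uv\in E(U)}w_{uv}\|F_u-F_v\|<\Gamma$. Put $\tau=\sqrt{\ln(4N)}$.

In polynomial time one can partition $U$ into clusters of $\nu$-weight at most $16e^\tau$ and a remainder of $\nu$-weight at most $\nu(U)/10$, cutting edges of $E(U)$ of total weight $O(\sqrt\tau\,\Gamma)$.

*Proof.* Choose positive lengths $\ell_{uv}\ge\|F_u-F_v\|$ with $\sum_{E(U)}w_{uv}\ell_{uv}\le\Gamma$. Set $c_u=\sum_{v:uv\in E(U)}w_{uv}\ell_{uv}$, so that $c(U)\le2\Gamma$.

We claim that in every nonempty $W\subseteq U$ we can find a nonempty $S\subseteq W$ with
$$\nu(S)\le16e^\tau,\qquad w(S,W\setminus S)\le\sqrt\tau\Big(\frac{32\Gamma}{\nu(W)}\nu(S)+c(S)\Big).\tag{1}$$
Given the claim, start with $W=U$ and remove such sets while $\nu(W)>\nu(U)/10$. The sets are disjoint, so the total cut weight is at most $322\sqrt\tau\,\Gamma$. It remains to prove the claim.

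**Setup.** Work in $L_2(W,\nu)$ with the self-adjoint operator $\mathcal L$ defined by
$$\langle f,\mathcal Lf\rangle_\nu=\mathcal E(f):=\sum_{uv\in E(W)}\frac{w_{uv}}{\ell_{uv}}(f_u-f_v)^2.$$
Let $\xi_i$ be an orthonormal eigenbasis, with eigenvalues $\lambda_i\ge0$. The heat kernel
$$h_t(u,v)=\sum_ie^{-t\lambda_i}\xi_i(u)\xi_i(v)$$
is positive semidefinite, and $h_0(u,u)=1/\nu_u$. Since $-\mathcal L$ generates a Markov chain, $h_t\ge0$ and $\sum_vh_t(u,v)\nu_v=1$. Set
$$\Lambda=16\Gamma/\nu(W),\qquad t=\tau/\Lambda.$$

**A large diagonal entry.** Apply operators to vector-valued maps coordinatewise, and sum squared norms and energies over coordinates. Let $\Pi$ be the projection onto the eigenvalues at most $\Lambda$. Since $\mathcal E(F)\le\Gamma$, we have $\|(I-\Pi)F\|_\nu^2\le\Gamma/\Lambda=\nu(W)/16$. Also $\|\phi-F\|_\nu^2\le\nu(W)/16$. Hence $\|(I-\Pi)\phi\|_\nu^2\le\nu(W)/4$, and in particular $\|\Pi\phi\|_\nu^2\ge\nu(W)/2$. Therefore
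$$\tfrac12e^{-\tau}\nu(W)\le\langle\phi,e^{-t\mathcal L}\phi\rangle_\nu=\sum_{u,v\in W}\nu_u\nu_v\,h_t(u,v)K_{uv}\le2\nu(W)\max_{u,v}h_t(u,v).$$
A positive semidefinite matrix attains its largest entry on the diagonal. So some $o\in W$ has
$$m:=h_t(o,o)\ge e^{-\tau}/4.$$

**A function with small support and low energy.** Let $h=h_{t/2}(o,\cdot)$. Then $h\ge0$, $\sum_v\nu_vh(v)=1$ and $\|h\|_\nu^2=m$. The numbers $\pi_i=e^{-t\lambda_i}\xi_i(o)^2/m$ sum to one, and $\mathcal E(h)/m=\sum_i\pi_i\lambda_i$. By Jensen's inequality,
$$e^{t\mathcal E(h)/m}\le\sum_i\pi_ie^{t\lambda_i}=\frac1{\nu_om}\le4Ne^\tau=e^{\tau^2+\tau}.$$
Since $\tau\ge1$, this gives $\mathcal E(h)\le2\tau\Lambda m$.

Put $f=\max\{h-m/4,0\}$. By Markov's inequality its support has $\nu$-weight at most $4/m\le16e^\tau$. Pointwise $f^2\ge h^2-mh/2$, so $\|f\|_\nu^2\ge m/2$. Truncation does not increase energy. Hence $\mathcal E(f)\le4\tau\Lambda\|f\|_\nu^2$.

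**Thresholding.** For every edge, the AM–GM inequality gives
$$|f_u^2-f_v^2|\le\frac{(f_u-f_v)^2}{2\sqrt\tau\,\ell_{uv}}+\sqrt\tau\,\ell_{uv}(f_u^2+f_v^2).$$
Summing over the edges,
$$\sum_{uv\in E(W)}w_{uv}|f_u^2-f_v^2|\le\sqrt\tau\sum_{u\in W}(2\Lambda\nu_u+c_u)f_u^2.$$
The two sides are the integrals over $\theta>0$ of the two sides of the cut inequality in (1), for $S=\{f^2>\theta\}$. Some nonempty level set therefore satisfies (1). ∎

### 2.3 Gaussian partitions

The last lemma is a standard form of Euclidean partitioning (compare [CC+]). We prove it by correlated sampling, as in [KT].

**Lemma 4.** Given vectors $(F_u)_{u\in U}$ and $\sigma>0$, one can sample in expected polynomial time a partition of $U$ such that, for all $u,v$,
$$\Pr[u,v\text{ separated}]\le\sigma\|F_u-F_v\|,\qquad \Pr[u,v\text{ together}]\le e^{-\sigma^2\|F_u-F_v\|^2/8}.$$

*Proof.* Let $\gamma_u$ be the density of $\mathcal N(\sigma F_u,I)$, and let $\gamma=\sum_u\gamma_u$. Draw independent pairs $(z_i,\theta_i)$, where $z_i$ has density $\gamma/|U|$ and $\theta_i$ is uniform in $[0,\gamma(z_i)]$. Label $u$ by the first $i$ with $\theta_i\le\gamma_u(z_i)$. Each trial succeeds for $u$ with probability $1/|U|$.

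Put $r=\sigma\|F_u-F_v\|$, and let $Z$ be standard normal. Then $q:=\int\min(\gamma_u,\gamma_v)=\Pr[|Z|\ge r/2]$. The labels of $u$ and $v$ agree with probability
$$\frac{\int\min(\gamma_u,\gamma_v)}{\int\max(\gamma_u,\gamma_v)}=\frac q{2-q}\le q\le e^{-r^2/8}.$$
They differ with probability at most $2(1-q)\le2r/\sqrt{2\pi}\le r$. ∎

## 3. Weighted small-set expansion

**Theorem 5.** The input consists of $R\subseteq V$, weights $y:R\to\mathbb R_{\ge0}$, and numbers $N,k\ge1$ and $B>0$, with $|R|\le kN$ and $y(R)\le k$. Suppose some nonempty $Q\subseteq R$ satisfies
$$|Q|\le N,\qquad \frac{|Q|}{2N}\le y(Q)\le1,\qquad\delta(Q)\le B\,y(Q).$$
Then a randomized polynomial-time algorithm finds, with high probability, a set $S\subseteq R$ with
$$|S|\le(1+\varepsilon)N,\qquad0<y(S)\le2,\qquad\delta(S)\le O_\varepsilon(D(N,k))\,B\,y(S).$$

*Proof.* For $v\in R$, put $\mu_v=1/N$ and $\nu_v=\mu_v+y_v$.

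**Step 1: the relaxation.** Find a positive semidefinite matrix $X$, indexed by $V$ and zero outside $R\times R$, such that for all $u,v,z$,
$$0\le X_{uv}\le X_{uu},\qquad X_{uv}+X_{vz}\le X_{vv}+X_{uz},\tag{2}$$
$$\sum_{v\in R}\mu_vX_{uv}\le X_{uu},\qquad\sum_{v\in R}y_vX_{uv}\le X_{uu},\tag{3}$$
$$\sum_{v\in R}y_vX_{vv}=1,\qquad\sum_{v\in R}\mu_vX_{vv}\le2,\qquad\sum_{uv\in E}w_{uv}\Delta_{uv}\le B.\tag{4}$$
Here $\Delta_{uv}=X_{uu}+X_{vv}-2X_{uv}$. The matrix $\mathbf 1_Q\mathbf 1_Q^{\mathsf T}/y(Q)$ is feasible.

**Step 2: unit vectors.** We use the normalization of [CMM]. On the vertices with $X_{uu}>0$, define
$$K_{uv}=\frac{X_{uv}}{\max\{X_{uu},X_{vv}\}},\qquad d(u,v)=1-K_{uv}.$$
The kernel $1/\max\{a,b\}=\int_0^\infty\mathbf 1[r\le1/a]\,\mathbf 1[r\le1/b]\,dr$ is positive semidefinite. By the Schur product theorem, $K$ is the Gram matrix of unit vectors $\phi_u$, and $\|\phi_u-\phi_v\|^2=2d(u,v)$.

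To see that $d$ is a pseudometric, we check $K_{uv}+K_{vz}\le1+K_{uz}$. By symmetry assume $X_{uu}\ge X_{zz}$. If $X_{vv}\ge X_{uu}$, then (2) gives
$$K_{uv}+K_{vz}=\frac{X_{uv}+X_{vz}}{X_{vv}}\le1+\frac{X_{uz}}{X_{vv}}\le1+K_{uz}.$$
Otherwise it gives
$$K_{uv}-K_{uz}=\frac{X_{uv}-X_{uz}}{X_{uu}}\le\frac{X_{vv}-X_{vz}}{X_{uu}}\le1-\frac{X_{vz}}{X_{vv}}\le1-K_{vz}.$$
By (2) and (3) we also have
$$K_{uv}\ge0,\qquad\sum_v\mu_vK_{uv}\le1,\qquad\sum_vy_vK_{uv}\le1.\tag{5}$$

For $r>0$ let $U_r=\{u:X_{uu}\ge r\}$, and write $\operatorname{len}(U)=\sum_{uv\in E(U)}w_{uv}d(u,v)$. If $X_{uu}\ge X_{vv}$, then (2) implies $X_{uu}-X_{vv}\le\Delta_{uv}$. If also $X_{vv}>0$, it implies $X_{vv}\,d(u,v)\le X_{uu}-X_{uv}\le\Delta_{uv}$. So (4) gives
$$\int_0^\infty y(U_r)\,dr=1,\qquad\int_0^\infty\nu(U_r)\,dr\le3,\qquad\int_0^\infty\big(\delta(U_r)+\operatorname{len}(U_r)\big)\,dr\le2B.$$
Some nonempty $U=U_r$ therefore satisfies $\nu(U)+(\delta(U)+\operatorname{len}(U))/B\le5y(U)$. Writing $Y=y(U)$, we have
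$$0<\nu(U)\le5Y,\qquad\delta(U)+\operatorname{len}(U)\le5BY.\tag{6}$$

**Step 3: Lipschitz approximation.** Let $\beta=\varepsilon/3$. By (5), every $d$-ball of radius $\frac12$ has at most $2N$ points. Apply Lemma 2 on $U$ with $\eta=\sqrt\beta/5\le\frac14$. This gives vectors $F_u$ and $L=O_\varepsilon(\sqrt{\log N})$ with
$$\sum_{uv\in E(U)}w_{uv}\|F_u-F_v\|<\Gamma:=6LBY.$$
Moreover,
$$d(u,v)>\beta\quad\Longrightarrow\quad\|F_u-F_v\|\ge\sqrt{2\beta}-2\eta\ge\sqrt\beta.\tag{7}$$

**Step 4: coarse clusters.** Let $\tau=\sqrt{\ln(4N)}$ and $M=\min\{16e^\tau,2k\}$. If $M=2k$, take $U$ as a single cluster; note that $\nu(U)\le2k$. Otherwise apply Lemma 3, whose hypotheses hold by (5) and Step 3.

In both cases the clusters have $\nu$-weight at most $M$, and the weight cut inside $U$ is $O(\sqrt{\log M}\,\Gamma)$. By (6), the union $U'$ of the clusters satisfies $y(U')\ge Y-\nu(U)/10\ge Y/2$.

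**Step 5: refinement.** Intersect the clusters with a partition from Lemma 4, using $\sigma^2=8\ln(4M/\beta)/\beta$. Call a resulting piece $P$ *good* if both $\mu(P)$ and $y(P)$ are at most $1+\varepsilon$.

Fix $u\in U'$. By (5), the set $\{v:d(u,v)\le\beta\}$ has $\mu$-weight and $y$-weight at most $1/(1-\beta)\le1+2\beta$. By (7), each other vertex in the cluster of $u$ stays with $u$ with probability at most $\beta/(4M)$. The expected $\nu$-weight of those that stay is at most $\beta/4$, so with probability at least $3/4$ it is at most $\beta$. In that case the piece containing $u$ is good.

By Markov's inequality, the good pieces carry at least half of $y(U')$ with probability at least $1/2$. The refinement cuts weight at most $4\sigma\Gamma$ with probability at least $3/4$. Both events hold with probability at least $1/4$, and then
$$\sum_{P\text{ good}}y(P)\ge\frac Y4,\qquad\sum_{P\text{ good}}\delta(P)\le\delta(U)+O_\varepsilon(\sqrt{\log M}\,\Gamma)=O_\varepsilon\big(\sqrt{\log N\log M}\big)BY.$$
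Since $\log M=O(\min\{\sqrt{\log N},\log k\})$, some good piece is the required set $S$. Repetition amplifies the success probability. ∎

**Proof of Theorem 1(c).** Apply Theorem 5 with $R=V$, $N=s$, $k=n/s$ and $y\equiv1/s$. Take $B$ between $s$ and $2s$ times the optimum. ∎

Here and below, unknown scales are guessed by trying polynomially many powers of two and keeping the best valid output. Runs with wrong guesses are stopped after polynomial time. If the optimum is zero, a sufficiently small guess forces the output cost to be zero.

## 4. From sets to partitions

We now turn Theorem 5 into a partitioning algorithm, losing only a constant factor for every $p$. The framework of covering, uncrossing and aggregating comes from [BF+, CW, CJ+]. Step 3 below removes the additional $\log^{1/p}k$ loss in [CJ+].

We use subadditivity of $\delta$ and posimodularity:
$$\delta(A\setminus B)+\delta(B\setminus A)\le\delta(A)+\delta(B).$$

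**Lemma 6** (uncrossing, [CW]). Given sets $Z_1,\dots,Z_T$, one can find in polynomial time disjoint sets $Z_t'\subseteq Z_t$ with the same union and with $\delta(Z'_t)\le\delta(Z_t)$.

*Proof.* If two of the sets intersect, posimodularity lets us remove the intersection from one of them without increasing its boundary. This preserves the union and decreases the total size. ∎

**Proposition 7.** Let $1\le p<\infty$ and $\lambda>0$. Suppose $R\subseteq V$ has a partition into possibly empty sets $Q_1,\dots,Q_k$ with $|Q_i|\le N$ and $\sum_i\delta(Q_i)^p\le k\lambda^p$. Then in randomized polynomial time one can find:

1. a partition of $R$ into pieces of size at most $(1+\varepsilon)N$;
2. a partition of $R$ into $k$ possibly empty groups of size at most $(2+\varepsilon)N$.

Both have $\ell_p$-cost $O_\varepsilon(D(N,k))\,k^{1/p}\lambda$, with boundaries measured in $G$.

*Proof.* Scale the edge weights so that $\lambda=1$. Let $A=O_\varepsilon(D(N,k))$ be eight times the approximation factor of Theorem 5 for parameters $(N,2k)$. Define
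$$\omega(S)=\max\{1,\delta(S)/A\}^{p-1}.$$

**Step 1: one set.** For any nonzero $y\ge0$ on $R$, we can find $S\subseteq R$ with
$$|S|\le(1+\varepsilon)N,\qquad y(S)>0,\qquad\omega(S)\delta(S)\le Ak\,\frac{y(S)}{y(R)}.\tag{8}$$
Indeed, let $b_i$ be the largest power of two not exceeding $\max\{1,\delta(Q_i)\}$. Then $\delta(Q_i)\le2b_i$ and $\sum_ib_i^p\le2k$. So some $i$ has $y(Q_i)\ge b_i^p\,y(R)/(2k)$.

Guess $b=b_i$ and $H\in[y(Q_i),2y(Q_i)]$. Apply Theorem 5 with weights $y/H$ and $B=4b$. Its hypotheses hold with $Q=Q_i$, because $y(Q_i)/H\in[\frac12,1]$ and $y(R)/H\le2k$. The output satisfies
$$\delta(S)\le\frac{Ab\,y(S)}{2H}\le Ab.$$
Thus $\omega(S)\le b^{p-1}$, and (8) follows from $b^p/(2H)\le k/y(R)$.

**Step 2: a multiple cover.** Let $m=\lceil\log_2n\rceil$, and start with $y\equiv1$. In round $t$, find a set $S_t$ satisfying (8) and halve $y$ on it. Once a vertex has been covered $m$ times, set its weight to zero. After at most $nm$ rounds, every vertex of $R$ has been covered at least $m$ times.

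Let $\rho_t$ be the ratio $y(S_t)/y(R)$ at the start of round $t$. That round multiplies $y(R)$ by at most $e^{-\rho_t/2}$. Before the last round, $y(R)\ge2^{-m}$. Hence $\sum_t\rho_t\le2\ln(n2^m)+1\le4m$, and
$$\sum_t\omega(S_t)\delta(S_t)\le4mAk.\tag{9}$$

**Step 3: rounding the cover.** Give index $t$ the *class* $\lceil\log_2\omega(S_t)\rceil\ge0$. For $v\in V$, let $I_j(v)$ be the set of indices $t$ of class $j$ with $v\in S_t$. Put
$$a_j=\frac1m\sum_{t\text{ of class }j}\delta(S_t)=\frac1m\sum_{uv\in E}w_{uv}\,|I_j(u)\triangle I_j(v)|.$$
By (9), $\sum_j2^ja_j\le8Ak$.

Choose $r$ uniformly from $\{1,\dots,m\}$, and independently order the indices at random. Define
$$W_j=\Big\{v:\sum_{i\ge j}|I_i(v)|\ge r\Big\},\qquad V_j=W_j\setminus W_{j+1}.$$
The sets $V_j$ partition $W_0=R$. Assign each $v\in V_j$ to the first index in $I_j(v)$, which is nonempty. Let $P_t\subseteq S_t$ be the set assigned to $t$.

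The choice of $r$ gives $\mathbb E\,\delta(W_j)\le\sum_{i\ge j}a_i$, and hence $\mathbb E\,\delta(V_j)\le2\sum_{i\ge j}a_i$. The probability that both ends of an edge $uv$ lie in $V_j$ and receive different indices is zero if $I_j(u)$ is empty. Otherwise it is at most
$$\frac{|I_j(u)|}m\cdot\frac{|I_j(u)\triangle I_j(v)|}{|I_j(u)\cup I_j(v)|}\le\frac{|I_j(u)\triangle I_j(v)|}m.$$
Consequently
$$\mathbb E\sum_t\omega(S_t)\delta(P_t)\le\sum_j2^j\Big(2\sum_{i\ge j}a_i+2a_j\Big)\le6\sum_j2^ja_j\le48Ak.$$
Repeat the sampling until this sum is at most $96Ak$.

For each $t$, take whichever of $P_t$ and $S_t$ has the smaller boundary. These sets cover $R$. Lemma 6 turns them into a partition of $R$ with $P_t'\subseteq S_t$ and $\delta(P'_t)\le\min\{\delta(P_t),\delta(S_t)\}$. Since $\omega\ge1$ and $\delta(S_t)^{p-1}\le A^{p-1}\omega(S_t)$,
$$\sum_t\delta(P'_t)\le96Ak,\qquad\sum_t\delta(P'_t)^p\le96A^pk.\tag{10}$$
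This proves assertion 1.

**Step 4: forming $k$ groups.** Sort the pieces by decreasing boundary and split them into consecutive batches of $k$, padding with empty sets. Give each group one piece from each batch, matching pieces with more vertices to groups that currently have fewer.

This rule keeps the difference between any two group sizes at most $(1+\varepsilon)N$. The smallest group has at most $|R|/k\le N$ vertices, so every group has at most $(2+\varepsilon)N$.

The boundary of a piece outside the first batch is at most the average boundary in the preceding batch. By (10), the boundary of each group is therefore at most that of its first piece plus $96A$. So the $\ell_p$-cost of the groups is at most
$$(96A^pk)^{1/p}+96Ak^{1/p}\le192Ak^{1/p}.\qquad∎$$

**Proof of Theorem 1(a) and (b).** If $p>\log_2k$, replace $p$ by $\log_2k$. This cannot decrease the cost of any partition, and it increases the cost of a $k$-part partition by at most a factor of two. So we may assume $p$ is finite. Part (b) is then Proposition 7 with $R=V$, after guessing $\lambda$.

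For (a), let $(P_i^*)$ be an optimal solution, where $P_i^*$ contains terminal $t_i$. For each $i$, compute a set $C_i$ of minimum boundary that contains $t_i$ and no other terminal. By Lemma 6 we may take these sets to be disjoint. Clearly $\delta(C_i)\le\delta(P_i^*)$.

If $t_j\notin Z$, then $C_j\setminus Z$ still isolates $t_j$. Posimodularity and the minimality of $C_j$ then give
$$\delta(Z\setminus C_j)\le\delta(Z)+\delta(C_j)-\delta(C_j\setminus Z)\le\delta(Z).$$
Let $R=V\setminus\bigcup_jC_j$ and $Q_i=P_i^*\cap R$. Removing the sets $C_j$ with $j\ne i$ from $P_i^*$ does not increase its boundary, and removing $C_i$ adds at most $\delta(C_i)$. Thus $\delta(Q_i)\le2\delta(P_i^*)$.

Apply Proposition 7 to $R$ with $N=n$ and $\varepsilon=1$. It returns groups $R_1,\dots,R_k$ of $\ell_p$-cost $O(D(n,k))\cdot\mathrm{OPT}$. The sets $C_i\cup R_i$ form a multiway cut, and its cost exceeds that of the groups by at most $\mathrm{OPT}$. ∎

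## 5. A barrier at exponent 1/2

Consider the following gap version of balanced separator, with gap $C$. Given a graph and $\theta>0$, distinguish between two cases.

- **Yes:** some $S$ with $n/3\le|S|\le2n/3$ has $\delta(S)\le\theta n$.
- **No:** every $S$ has $\delta(S)\ge C\theta|S|(1-|S|/n)$.

The best known gap is $C=O(\sqrt{\log n})$ [ARV]. The next reduction combines the terminal gadget of [BF+, CW] with a Cartesian power.

**Proposition 8.** Fix $p\in(1,\infty]$. For every $\gamma\ge2$ there is $t=O_p(\log\gamma)$ such that the problem above with $C=20t\gamma$ reduces to $\gamma$-approximating $\ell_p$-norm multiway cut on $O(n^t)$ vertices.

*Proof.* Let $q=1-1/p$. Choose the least $t$ for which $k=\lfloor(3/2)^t\rfloor$ satisfies $k^q>36\gamma$. Take the $t$-th Cartesian power of $G$, divide its weights by $n^t$, and call its cut function $\partial$. Add $k$ terminals, each joined to every vertex of $V^t$ by an edge of weight $t\theta/(kn^t)$. A part consisting of one terminal and a set $Z\subseteq V^t$ of density $x$ has boundary
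$$\partial(Z)+t\theta\big[x(1-1/k)+(1-x)/k\big].$$

In the Yes case, consider the $2^t$ products of copies of $S$ and $V\setminus S$. Each has density $x\le1/k$ and $\partial$-value at most $3t\theta x$. Pack them greedily into $k$ groups of density at most $2/k$. Every part then has boundary at most $9t\theta/k$, so $\mathrm{OPT}\le9t\theta k^{-q}$.

In the No case, apply the hypothesis on every axis-parallel line. The Efron–Stein inequality gives
$$\partial(Z)\ge C\theta\sum_{i=1}^t\mathbb E\operatorname{Var}_i(\mathbf 1_Z)\ge C\theta\,x(1-x).$$
If some part has density at least $1/2$, its boundary is at least $t\theta/4$. Otherwise every part of density $x$ has boundary at least $C\theta x/2$. The densities sum to one, so the cost is then at least $10\gamma t\theta k^{-q}$. Either way, $\mathrm{OPT}>\gamma\cdot9t\theta k^{-q}$. ∎

Suppose some fixed $p>1$ admitted a polynomial-time $O(\log^an)$-approximation with $a<1/2$. Taking $\gamma=\log^{a'}n$ with $a<a'<1/2$ would solve the gap problem with $C=o(\sqrt{\log n})$ in time $n^{O(\log\log n)}$. Barring such an improvement on ARV, the best exponent for $\ell_p$-norm multiway cut lies in $[1/2,3/4]$ for every $p>1$. Whether it equals $1/2$ remains open.
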